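# Tame fundamental groups are finitely presented, with bounds on the number of relations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shusterman proved that the fundamental group of a smooth projective curve over a finite field has a finite balanced presentation. We prove that the tame fundamental group of every connected scheme of finite type over a finite or algebraically closed field is finitely presented, with bounds that are uniform in families. For complements of normal crossings divisors in smooth projective varieties we bound the number of relations explicitly, and the bound is asymptotically optimal up to a factor 2. For arbitrary curves over finite fields we compute the deficiency exactly.

## 1. Introduction

Generation and presentation are meant in the profinite sense. The *deficiency* $\operatorname{def}\Pi$ is the maximum, over finite presentations of $\Pi$, of the number of generators minus the number of relations. Thus $\Pi$ has a *balanced* presentation exactly when $\operatorname{def}\Pi\ge0$.

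The tame fundamental group $\pi_1^t(X)$ is recalled in §2.1. It equals $\pi_1(X)$ when $X$ is proper. For non-proper $X$ in characteristic $p$, the full group $\pi_1(X)$ need not even be finitely generated. A variety is *good* if it is the complement of a strict normal crossings (snc) divisor in a smooth connected projective variety.

### Previous results

* Shusterman [Sh] proved that $\pi_1(X)$ has a finite balanced presentation when $X$ is a smooth projective curve over a finite field. Liu [Liu] proved equivariant variants and a conditional analogue for number fields.
* Esnault, Shusterman and Srinivas [ESS] proved that $\pi_1^t(X)$ is finitely presented when $X$ is good. They note that the general case does not follow by descent, because a cover that becomes tame on an alteration need not be tame. They also write: "Obtaining (a good bound on) the number of relations in higher dimension remains a challenge."
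* Lara, Srinivas and Stix [LSS] proved finite presentation for proper schemes. Chowdhury and Modin [CM] extended this to proper stacks with finite inertia.
* Achinger, Hübner, Lara and Stix [AHLS, Theorems 2.6.1 and 2.6.3] proved that $\pi_1^t(X)$ is finitely generated for every connected $X$ of finite type over an algebraically closed field. They proved finite presentation when $X$ has a suitable cover by good varieties, and state that it "remains an open question in general".

### New results

Our first theorem answers this question.

**Theorem A.** *Let $k$ be a finite or algebraically closed field, or any field with finitely presented absolute Galois group. For every connected scheme $X$ of finite type over $k$, the group $\pi_1^t(X)$ is finitely presented.*

**Theorem B.** *Let $\mathcal X\to\Sigma$ be of finite type, with $\Sigma$ Noetherian. There is a constant $c$ with the following property. For every morphism $\operatorname{Spec}k\to\Sigma$ with $k$ finite or algebraically closed, and every connected component $X$ of $\mathcal X_k$, the group $\pi_1^t(X)$ has a presentation with at most $c$ generators and at most $c$ relations.*

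In particular, $c$ does not depend on the characteristic. The next theorem addresses the challenge from [ESS].

**Theorem C.** *Let $k$ be finite or algebraically closed. Let $\bar X/k$ be smooth, projective and geometrically connected, of dimension $m\ge1$. Let $H$ be very ample, let $D$ be a possibly empty snc divisor, and put $X=\bar X\setminus D$. Set*
$$d=H^m,\qquad w=\big(K_{\bar X}+D+(m+1)H\big)\cdot H^{m-1},\qquad B=\lfloor w^2/d\rfloor .$$

1. *If $k$ is algebraically closed, $\pi_1^t(X)$ has a presentation with $w$ generators and $w+B$ relations.*
2. *If $k$ is finite, $\pi_1^t(X)$ has a presentation with $w+1$ generators and $w+B$ relations. Hence $\operatorname{def}\pi_1^t(X)\ge1-B$.*
3. *In every positive characteristic there are smooth projective surfaces over finite fields with $B\to\infty$ and $\operatorname{def}\pi_1(X)\le-(\tfrac12-o(1))B$.*

For example, $d^2$ generators and $d^3$ relations suffice for a smooth projective variety of degree $d$, in any dimension.

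Finally, we determine exactly which curves, possibly singular, open or reducible, satisfy the conclusion of Shusterman's theorem. This is a short complement that builds on the smooth cases treated in [Sh] and [ESS].

**Theorem D.** *Let $X$ be a connected separated one-dimensional scheme of finite type over a finite field. Let $c(X)$ be the number of connected components of its normalization that are projective of positive genus. Then*
$$\operatorname{def}\pi_1^t(X)=1-c(X).$$
*Thus $\pi_1^t(X)$ has a balanced presentation if and only if $c(X)\le1$. This holds for every irreducible curve.*

The main new step is Proposition 3.2. If a representation of $\pi_1(X)$ becomes tame on a scheme of finite type surjecting onto $X$, then its wild inertia elements lie in finitely many conjugacy classes. The failure of tameness to descend therefore costs only finitely many relations. We use de Jong's alterations and no form of resolution of singularities.

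## 2. Preliminaries

Let $p$ be the characteristic of $k$. We write $h^i$ for $\dim H^i$.

### 2.1. Tame fundamental groups

A *test point* of $X$ consists of a field $K\supset k$, a point $x\in X(K)$, and a valuation ring $\mathcal O\supset k$ of an algebraic closure $\bar K$. Its *wild inertia group* is the Sylow $p$-subgroup of the inertia group of $\mathcal O$ in $\operatorname{Aut}(\bar K/K)$. It is trivial if $p=0$.

A *wild element of $X$* is an element of $\pi_1(X)$ that lies in the image of such a group, for some choice of path to the base point. Morphisms send wild elements to wild elements. The group $\pi_1^t(X)$ is the quotient of $\pi_1(X)$ by the closed subgroup generated by the wild elements. It is the group $\pi_1^t(X/k)$ of [AHLS].

Allowing only $\operatorname{trdeg}(K/k)\le1$ gives the curve-tame group of [KS] and [ESS]. All our proofs apply with either convention.

Let $V\subset\bar V$ be good. A Galois cover of $V$ is tame exactly when it is tamely ramified at the generic points of the boundary. By Abhyankar's lemma it is then dominated, étale locally on $\bar V$, by a Kummer cover of degree prime to $p$. In particular, **its inertia groups over all points of $\bar V$ have order prime to $p$**. See [SGA1, XIII §5] and [KS, §§4–5].

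If $X'$ is a connected component of $X_{\bar k}$, there is an exact sequence
$$1\to\pi_1^t(X')\to\pi_1^t(X)\to\operatorname{Gal}_k,\tag{2.1}$$
and the last map has open image. For $\pi_1$ this is [SGA1, IX 6.1]. The inertia group of a test point fixes $\bar k$, since $\bar k$ injects into the residue field of $\mathcal O$. So $X$ and $X'$ have the same wild elements, which gives (2.1).

### 2.2. Counting relations

For a finitely generated profinite group $\Pi$, put
$$\chi_2(\Pi,M)=h^0(\Pi,M)-h^1(\Pi,M)+h^2(\Pi,M),\qquad \varepsilon(\Pi)=\sup_{\ell,M}\left\lceil\frac{\chi_2(\Pi,M)}{\dim M}\right\rceil .$$
Here $\ell$ runs over all primes, and $M$ over the finite simple $\mathbb F_\ell[[\Pi]]$-modules.

**Lemma 2.1** (Lubotzky [Lub]). *Let $F$ be free profinite of rank $s$, and let $F\to\Pi$ be a surjection with kernel $R\neq1$. The least number of normal generators of $R$ is $\max\{1,s-1+\varepsilon(\Pi)\}$. If $\varepsilon(\Pi)<\infty$, then $\operatorname{def}\Pi=1-\varepsilon(\Pi)$.*

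We recall the reason. Normal generation can be tested modulo the intersection of the maximal proper open $F$-invariant subgroups of $R$. The resulting quotient is a product of finite irreducible $F$-groups. Its nonabelian part needs at most one normal generator. Its $M$-isotypic part needs $\lceil\dim\operatorname{Hom}_F(R,M)/\dim M\rceil$ generators. The five-term sequence gives
$$\dim\operatorname{Hom}_F(R,M)=(s-1)\dim M+\chi_2(\Pi,M).$$
This identity also holds when $R=1$. So every presentation on $s$ generators has at least $s-1+\varepsilon(\Pi)$ relations, and this number is attained for large $s$.

The next lemma is the computation of [Sh], written as an equality.

**Lemma 2.2.** *Let $1\to N\to\Pi\to\widehat{\mathbb Z}\to1$ be exact, with $N$ finitely presented, and let $\phi$ generate $\widehat{\mathbb Z}$. Then $\chi_2(\Pi,M)=\dim H^2(N,M)^\phi$.*

*Proof.* For $i\le2$ the group $H^i(N,M)$ is finite, so its $\phi$-invariants and $\phi$-coinvariants have the same dimension $a_i$. The Hochschild–Serre sequence gives $h^i(\Pi,M)=a_i+a_{i-1}$, with $a_{-1}=0$. The alternating sum is $a_2$. ∎

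### 2.3. Smooth curves

Let $C$ be a smooth connected curve over an algebraically closed field, of genus $g$ with $n$ punctures. Let $M$ be a finite $\mathbb F_\ell[[\pi_1^t(C)]]$-module. We use three known facts.

* **(C1)** The group $\pi_1^t(C)$ is generated by $2g+\max(n-1,0)$ elements [SGA1, XIII 2.12].
* **(C2)** If $C$ is affine or $C=\mathbb P^1$, then $H^2(\pi_1^t(C),M)=0$ [ESS, Theorem 1.2].
* **(C3)** If $C$ is projective and $g>0$, then $H^2(\pi_1(C),M)=H^2(C,M)$. This group vanishes for $\ell=p$, and is dual to $H^0(C,M^\vee(1))$ for $\ell\ne p$. In particular its dimension is at most $\dim M$. See [NSW, §10.1].

## 3. Finiteness of wild inertia

In this section $k$ is algebraically closed, and $f:Y\to X$ is a surjective morphism of $k$-schemes of finite type.

**Definition.** A *chart for $f$* over a locally closed subscheme $S\subset X$ consists of:

* a good variety $V$ with snc compactification $\bar V$, and a morphism $u:V\to Y$;
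* a finite group $G$ acting on $\bar V$, and a nonempty $G$-stable open subset $V'\subset V$;
* a factorization of $fu|_{V'}$ as $V'\to S'\to S\subset X$, where $V'\to S'$ is a $G$-torsor and $S'\to S$ is finite, radicial and surjective.

The *weight* of the chart is
$$\nu=\sum_{g\in G}\#\{\text{irreducible components of the fixed scheme }\bar V^g\}.$$

We use de Jong's equivariant theorem [dJ, Theorem 7.3]. Let $T$ be a $k$-variety and $G_0\subset\operatorname{Aut}_kT$ a finite group. The theorem gives an alteration $V\to T$, a projective snc compactification $\bar V$ of $V$, and a finite group $G\subset\operatorname{Aut}_k\bar V$ preserving $V$. The alteration is equivariant for a surjection $G\to G_0$, and $k(V)^G/k(T)^{G_0}$ is purely inseparable.

**Lemma 3.1.** *The scheme $X$ is a finite union of locally closed subschemes that carry charts for $f$.*

*Proof.* By Noetherian induction, it suffices to find a chart over a dense open subset of any smooth integral affine locally closed $S_0\subset X$.

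The fibre of $f$ over the generic point of $S_0$ has a point over a finite normal extension $L/k(S_0)$. Let $T$ be the normalization of $S_0$ in $L$. After shrinking $S_0$, this point extends to an $X$-morphism $T\to Y$.

Apply de Jong's theorem to $T$ and $G_0=\operatorname{Aut}(L/k(S_0))$, and let $u$ be the composite $V\to T\to Y$. Since $L/k(S_0)$ is normal, $k(V)^G$ is purely inseparable over $k(S_0)$.

Choose a dense open $S\subset S_0$ whose preimage $V'\subset V$ is finite over $S$ and has free $G$-action. Then $S'=V'/G$ is the normalization of $S$ in a finite purely inseparable extension. So $S'\to S$ is finite, radicial and surjective. ∎

**Proposition 3.2.** *Let $X$ be connected, and let $\rho:\pi_1(X)\to Q$ be a continuous homomorphism to a profinite group. Suppose that $\rho$ kills the images of the wild elements of all connected components of $Y$.*

*If $S\subset X$ carries a chart of weight $\nu$, then $\rho$ sends the wild elements of $S$ into at most $\nu$ conjugacy classes of $Q$. Consequently, $\rho$ sends the wild elements of $X$ into finitely many conjugacy classes.*

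*Proof.* Every test point of $X$ factors through one of the subschemes in Lemma 3.1. So the last assertion follows from the first. We may assume $p>0$. A *$p$-element* is an element that generates a pro-$p$ group.

**Step 1: inertia groups on a model.** We have $\pi_1(S')=\pi_1(S)$. Every test point of $S$ lifts to $S'$ after a purely inseparable extension of $K$. So $S$ and $S'$ have the same wild elements.

Let $\Gamma$ be the image of $\pi_1(S')\to Q\times G$, and let $\Delta$ be the kernel of the surjection $\Gamma\to G$. Write $\Gamma=\operatorname{Gal}(\Omega/k(S'))$, so that $\Delta=\operatorname{Gal}(\Omega/k(V))$. Let $W$ be the normalization of $\bar V$ in $\Omega$. It is integral over $\bar V$, hence separated and universally closed over $k$. The group $\Gamma$ acts on $W$, and $\Delta$ acts transitively on the fibres of $W\to\bar V$.

For $z\in W$, let $I_z\subset\Gamma$ be its inertia group. Thus $\gamma\in I_z$ exactly when $z$ lies in the fixed scheme $W^\gamma$. These groups have three properties.

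**(a)** *The group $I_z\cap\Delta$ has order prime to $p$.* Indeed, $\Delta$ is the image of $\pi_1(V')$ in $Q$. Since $V\to X$ factors through $Y$, the map $\pi_1(V')\to Q$ factors through the surjection $\pi_1(V')\to\pi_1^t(V)$. So $\Omega/k(V)$ comes from tame covers of $V$, and Abhyankar's lemma applies.

**(b)** *If $z$ lies over $y\in\bar V$, then $I_z$ surjects onto the inertia group of $y$ in $G$.* This is the usual surjectivity of inertia groups in a tower of Galois extensions, here over the normal variety $\bar V/G$.

**(c)** *If $z$ is a specialization of $\zeta$, then $I_\zeta\subset I_z$.* Indeed, each $W^\gamma$ is closed, because $W$ is separated.

**Step 2: wild elements lie in inertia groups.** Let $\sigma$ lie in the wild inertia group of a test point $(K,x,\mathcal O)$ of $S'$. Its image $\gamma\in\Gamma$ is a $p$-element. For a suitable lift $\tilde x\in W(\bar K)$ of $x$, the point $\sigma(\tilde x)$ is the translate of $\tilde x$ by $\gamma$.

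The valuative criterion gives $W(\bar K)=W(\mathcal O)$. Since $\sigma$ acts trivially on the residue field of $\mathcal O$, the element $\gamma$ fixes the reduction of $\tilde x$. Hence $\gamma\in I_z$ for some $z\in W$.

**Step 3: counting classes.** Consider the pairs $(g,F)$ in which $g\in G$ has $p$-power order and $F$ is an irreducible component of $\bar V^g$. There are at most $\nu$ such pairs.

For each pair, choose $\zeta_F\in W$ over the generic point of $F$. By (b), $g$ lifts to $I_{\zeta_F}$. Taking the $p$-part of a lift gives a $p$-element $\gamma_{g,F}\in I_{\zeta_F}$ that maps to $g$.

Let $\gamma$ be any $p$-element of any $I_z$. We show that it is conjugate to one of the $\gamma_{g,F}$.

Let $g\in G$ and $y\in\bar V$ be the images of $\gamma$ and $z$. Then $y$ lies on some component $F$ of $\bar V^g$. By going up, some specialization of $\zeta_F$ lies over $y$. After moving $z$ and conjugating $\gamma$ by an element of $\Delta$, we may assume that $z$ is this specialization. This does not change $g$. By (c), $\gamma':=\gamma_{g,F}$ lies in $I_z$.

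Put $A=I_z\cap\Delta$, and let $J$ be the preimage of $\langle g\rangle$ in $I_z$. By (a), the groups $\langle\gamma\rangle$ and $\langle\gamma'\rangle$ both map isomorphically onto $\langle g\rangle$, and both are Sylow $p$-subgroups of $J$. Since $J=A\langle\gamma\rangle$, Sylow's theorem gives $a\in A$ with $a\langle\gamma\rangle a^{-1}=\langle\gamma'\rangle$. The elements $a\gamma a^{-1}$ and $\gamma'$ of $\langle\gamma'\rangle$ have the same image in $G$, so they are equal.

Thus the wild elements of $S$ map into at most $\nu$ conjugacy classes of $\Gamma$. Projecting to $Q$ finishes the proof. ∎

## 4. Proof of Theorem C

We make the strategy of [ESS] effective. The Euler characteristic argument in §4.2 and the Artin–Schreier bundle in §4.4 originate there.

### 4.1. Reductions

Let $g$ be the genus of a general curve section of $\bar X_{\bar k}$ by hyperplanes. Put
$$n=D\cdot H^{m-1},\qquad e=2g-2+n,\qquad a=2g+\max(n-1,0).$$
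Adjunction gives $w=e+2d$. If $d=1$ and $D=\emptyset$, then $X=\mathbb P^m$ and parts 1 and 2 are clear. We exclude this case. Then
$$w\ge1,\qquad a\le e+d\le w.\tag{4.1}$$

**Proposition 4.1.** *The group $N=\pi_1^t(X_{\bar k})$ is generated by $a$ elements. For every prime $\ell$ and every finite $\mathbb F_\ell[[N]]$-module $M$, we have $h^2(N,M)\le B\dim M$.*

The proposition gives $\varepsilon(N)\le B+1$, so Lemma 2.1 with $s=w$ proves part 1. For finite $k$, (2.1) and Lemma 2.2 give $\varepsilon(\pi_1^t(X))\le B$. Lemma 2.1 with $s=w+1$ then proves part 2.

Projection to the plane gives $2g-2\le d(d-3)$. So when $D=\emptyset$ we have $w\le d(d-1)$ and $w+B\le d^2(d-1)$. This justifies the example following Theorem C.

To prove the proposition, assume $k=\bar k$ and put $r=\dim M$. For $m=1$ it follows from (C1)–(C3), since $B\ge1$ when $g>0$.

For $m\ge2$ we use the Lefschetz theorem of Esnault and Kindler [EK, Theorem 1.1]. A smooth hyperplane section transverse to $D$ induces an isomorphism of tame fundamental groups if $m\ge3$, and a surjection if $m=2$. Such sections exist by Bertini's theorem, and they have the same $d,g,n$.

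We may therefore assume $m=2$. Fix such a section $\bar C$, and put $C=\bar C\setminus D$. By (C1), $N$ is generated by $a$ elements.

### 4.2. The case $\ell\ne p$

We have $H^i(N,M)=H^i(X,M)$ for $i\le1$, and $H^2(N,M)$ injects into $H^2(X,M)$ [ESS, Lemma 3.2 and Corollary 3.3]. A 1-cocycle is determined by its values on generators, so
$$h^1(X,M)-h^0(X,M)\le(a-1)r.$$

Since $M$ is tame, Deligne's theorem [Ill, Corollaire 2.7] gives $\chi(X,M)=r\chi(X)$ and $\chi(C,M)=-er$.

The surface $X\setminus C$ is affine, so its cohomology vanishes above degree 2. The Gysin sequence therefore gives a surjection $H^1(C,M)\to H^3(X,M)$ and an isomorphism $H^2(C,M)\cong H^4(X,M)$. Hence
$$h^3(X,M)-h^4(X,M)\le h^1(C,M)-h^2(C,M)=er+h^0(C,M)\le(e+1)r.$$
Combining these estimates with (4.1), we get
$$h^2(N,M)\le(\chi(X)+a+e)\,r\le(\chi(X)+2e+d)\,r.\tag{4.2}$$

### 4.3. A Chern class inequality

We claim that
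$$\chi(X)+2e+d\le w^2/d.\tag{4.3}$$
The left side is an integer, so (4.2) and (4.3) settle the case $\ell\ne p$.

Let $P$ be the bundle of first-order principal parts of $\mathcal O(H)$. It is an extension of $\mathcal O(H)$ by $\Omega^1(H)$, and it is globally generated because $H$ is very ample. Push out along $\Omega^1\to\Omega^1(\log D)$. This gives a bundle $\mathcal J$ of rank 3 with exact sequences
$$0\to\Omega^1(\log D)(H)\to\mathcal J\to\mathcal O(H)\to0,\qquad 0\to P\to\mathcal J\to\bigoplus_i\mathcal O_{D_i}(H)\to0,$$
where the $D_i$ are the components of $D$.

The bundle $\mathcal J$ is nef. To see this, let $L$ be a quotient line bundle of the pullback of $\mathcal J$ to a smooth projective curve. Either the pullback of $P$ maps nontrivially to $L$, or $L$ is a quotient of the pullback of $\bigoplus\mathcal O_{D_i}(H)$. Both sheaves are globally generated. So $L$ has a nonzero section, and $\deg L\ge0$.

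The tautological class on $\mathbb P(\mathcal J)$ is thus nef. Its top self-intersection $c_1(\mathcal J)^2-c_2(\mathcal J)$ is therefore nonnegative.

We have $c_2(\Omega^1(\log D))=\chi(X)$ and $(K_{\bar X}+D)\cdot H=e-d$. The first exact sequence then gives
$$c_1(\mathcal J)=K_{\bar X}+D+3H,\qquad c_2(\mathcal J)=\chi(X)+2(e-d)+3d=\chi(X)+2e+d.$$
By the Hodge index theorem, $c_1(\mathcal J)^2\le(c_1(\mathcal J)\cdot H)^2/H^2=w^2/d$. This proves (4.3).

### 4.4. The case $\ell=p$

Let $j:X\to\bar X$ be the inclusion. By [ESS, Proposition 4.1], $H^2(N,M)$ injects into $H^2(\bar X,j_*M)$.

Let $\Gamma$ be the image of $N$ in $\mathrm{GL}(M)$. Let $\tau:T\to\bar X$ be the normalization of $\bar X$ in the corresponding cover, and put
$$E=(\tau_*\mathcal O_T\otimes_{\mathbb F_p}M)^\Gamma.$$

Push forward the Artin–Schreier sequence of $T$, tensor with $M$, and take $\Gamma$-invariants. This gives a sequence of étale sheaves
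$$0\to j_*M\to E\xrightarrow{\Phi-1}E\to0,$$
with $\Phi$ Frobenius-linear. It is exact because the stalks of $\tau_*\mathbb F_p\otimes M$ are induced from inertia groups, which have order prime to $p$.

For a Frobenius-linear map $\Phi$ on a finite-dimensional $k$-vector space, $\Phi-1$ is surjective. The $\mathbb F_p$-dimension of its kernel is at most the $k$-dimension of the space. Together with Serre duality, this gives
$$h^2(N,M)\le h^2(\bar X,E)=h^0(\bar X,E^\vee(K_{\bar X})).\tag{4.4}$$

We next describe $E$ locally. Let $R$ be the strict henselization of $\bar X$ at a closed point, with $D$ given by $x_1\cdots x_s=0$. By Abhyankar's lemma, $M$ is trivialized by
$$R'=R[z_1,\dots,z_s]/(z_i^t-x_i)$$
for some $t$ prime to $p$. Then $E_R=(R'\otimes M)^{\mu_t^s}$. An eigenbasis $m_1,\dots,m_r$ of $k\otimes M$ gives an $R$-basis $z^{\alpha_1}\otimes m_1,\dots,z^{\alpha_r}\otimes m_r$ of $E_R$, with all exponents in $[0,t-1]$. So $E$ is locally free of rank $r$.

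Each monomial $z^{\alpha_i}$ divides $x_1\cdots x_s$ in $R'$. The monomial and the quotient are both invariant under the kernel of $\mu_t^s\to\Gamma$, so they are local functions on $T$. Hence
$$\mathcal O_T(-\tau^*D)\otimes M\subset\tau^*E\subset\mathcal O_T\otimes M.$$
Dualizing gives a map $\tau^*E^\vee\to\mathcal O_T(\tau^*D)^{\oplus r}$ that is an isomorphism over $X$.

Let $L$ be a line bundle on $\bar C$, and let $C'$ be the normalization of a component of $\tau^{-1}\bar C$. A nonzero section of $E^\vee|_{\bar C}\otimes L$ yields a nonzero section of the pullback of $L(D)^{\oplus r}$ to $C'$. This forces $\deg L+n\ge0$. Subtracting a point from $L$ lowers $h^0$ by at most $r$, so for every $L$ we obtain
$$h^0(\bar C,E^\vee\otimes L)\le r\max(0,\deg L+n+1).$$

Now filter the sections of $E^\vee(K_{\bar X})$ by their order of vanishing along $\bar C$. Since $K_{\bar X}\cdot H+n=e-d$, we get
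$$h^0(\bar X,E^\vee(K_{\bar X}))\le\sum_{i\ge0}h^0\big(\bar C,E^\vee(K_{\bar X}-iH)\big)\le r\sum_{i\ge1}\max(0,e+1-id).$$
The last sum is an integer. Comparison with an integral bounds it by $\max(0,e+1)^2/(2d)\le w^2/d$. With (4.4), this proves Proposition 4.1. ∎

### 4.5. Sharpness

Let $q$ be a power of $p$, and let $C$ be the Fermat curve of degree $t=q+1$ over $\mathbb F_{q^2}$. Its genus $g$ satisfies $2g=q(q-1)$. It is a maximal curve, so geometric Frobenius acts on $H^1(C_{\bar k},\mathbb Z_\ell)$ as the scalar $-q$ for $\ell\ne p$.

Take $X=C\times C$ and $H=\mathcal O(1,1)$. Then $d=2t^2$ and $K_X=(t-3)H$, so $w=td$ and $B=2(q+1)^4$.

Here $N=\pi_1(C_{\bar k})^2$. By the Künneth formula, $H^2(N,\mu_\ell)$ contains $H^1(C_{\bar k},\mathbb F_\ell)^{\otimes2}(1)$. Frobenius acts on this subspace as $(-q)^2/q^2=1$. Lemmas 2.1 and 2.2 give
$$\operatorname{def}\pi_1(X)\le1-q^2(q-1)^2.$$
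Letting $q\to\infty$ proves part 3. ∎

## 5. Proofs of Theorems A and B

Assume first that $k$ is algebraically closed. A *good cover* of $X$ is a composite $Y\to U\to X$ in which:

* $U$ is the disjoint union of the members of a finite affine open cover of $X$;
* $Y\to U$ is proper and surjective;
* every connected component of $Y$ is good.

Good covers exist by de Jong's theorem, applied to the irreducible components of $U$. They are of effective descent for finite étale covers. Indeed, both factors have this property universally [SGA1, IX 4.12].

Put $Y_1=Y\times_XY$ and $Y_2=Y\times_XY\times_XY$. For connected $X$, the van Kampen theorem ([SGA1, IX §5], [St, Corollary 5.3]) describes $\pi_1(X)$ as follows. Take the free profinite product of the groups $\pi_1(Y_v)$, for $v\in\pi_0(Y)$, and of a free group on letters $t_e$, for $e\in\pi_0(Y_1)$. Then impose:

* **(R1)** a set of at most $|\pi_0(Y)|+|\pi_0(Y_2)|$ relations, namely the spanning tree and cocycle relations;
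* **(R2)** the relations $\alpha_e(\gamma)t_e=t_e\beta_e(\gamma)$ for all $e$ and all $\gamma\in\pi_1(Y_{1,e})$, where $\alpha_e,\beta_e$ are induced by the two projections.

As in [LSS] and [AHLS], we apply this twice. To keep track of bounds, define a *datum* on a possibly disconnected $X$ to consist of:

* good covers $Y\to X$ and $Z\to Y_1$;
* an snc compactification, with a very ample divisor, of each component of $Y$ and $Z$;
* finitely many locally closed subschemes covering $X$, each with a chart for $Y\to X$.

By Lemma 3.1, a datum always exists. Its *size* is the largest of the following numbers:

* the numbers of connected components of $Y$, $Y_1$, $Y_2$, $Z$ and $Z\times_{Y_1}Z$;
* the invariants $w$ of the positive-dimensional components of $Y$ and $Z$;
* the sum of the weights of the charts.

**Proposition 5.1.** *If $X$ has a datum of size at most $b$, then the tame fundamental group of each connected component of $X$ has a presentation with at most $2b^2$ generators and $7b^3$ relations.*

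*Proof.* By restricting the datum, we may assume that $X$ is connected. Let $Q$ be the quotient of $\pi_1(X)$ by the closed normal subgroup generated by the images of the wild elements of all the $Y_v$. Then $Q$ has the van Kampen presentation above, with each $\pi_1(Y_v)$ replaced by $\pi_1^t(Y_v)$.

By Theorem C(1), each $\pi_1^t(Y_v)$ has a presentation with at most $b$ generators and $b+b^2$ relations. So $Q$, and hence its quotient $\pi_1^t(X)$, is generated by at most $b^2+b$ elements.

Apply the same count of generators to $Z\to Y_1$. It shows that the groups $\pi_1^t(Y_{1,e})$ have generating sets of total size at most $b^2+b$.

In the presentation of $Q$, the maps $\alpha_e$ and $\beta_e$ factor through $\pi_1^t(Y_{1,e})$. Relation (R2) says that two continuous homomorphisms from this group agree, so it need only be imposed on generators. Thus $Q$ has a presentation on the above generators with at most
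$$b(b+b^2)+2b+(b^2+b)$$
relations.

The kernel of $Q\to\pi_1^t(X)$ is generated by the images of the wild elements of $X$. By construction, $\pi_1(X)\to Q$ satisfies the hypothesis of Proposition 3.2. So these images form at most $b$ conjugacy classes. Adding one relation for each class gives a presentation of $\pi_1^t(X)$ with at most $b^3+2b^2+4b\le7b^3$ relations. ∎

**Proof of Theorem A.** Proposition 5.1 settles the case of algebraically closed $k$. The general case follows from (2.1), because finite presentation passes to open subgroups and to extensions. ∎

**Proof of Theorem B.** We first treat algebraically closed fields. By Noetherian induction, we may assume that $\Sigma$ is integral, and it suffices to find a bound over a nonempty open subset.

Choose a datum on the geometric generic fibre of $\mathcal X$. It involves finitely many schemes and morphisms of finite type. So it spreads out over an integral scheme $\Sigma'$ that is dominant and of finite type over $\Sigma$.

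The conditions defining a datum also spread out [EGA, §§8, 9, 17.7]. They say that certain morphisms are immersions, open immersions, proper, finite, radicial, surjective or torsors. They also require nonempty fibres, and smooth projective compactifications with geometrically connected fibres, relative snc boundaries and relatively very ample bundles. We may therefore choose $\Sigma'$ so that every geometric fibre carries a datum.

The sizes of these data are bounded. The invariants $w$ are intersection numbers, hence constant. Fixed schemes commute with base change. The numbers of connected and irreducible components of geometric fibres are bounded in any family of finite type over a Noetherian base [EGA, 9.7.8–9.7.9].

The image of $\Sigma'$ contains a nonempty open subset of $\Sigma$, and every algebraically closed point of that subset lifts to $\Sigma'$. Proposition 5.1 gives the required bound there.

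Now let $k$ be finite. By (2.1), $\pi_1^t(X)$ is an extension of $\widehat{\mathbb Z}$ by a group $N$ to which the bound just proved applies. Say $N$ has a presentation with $s\ge1$ generators and $t$ relations. Then $h^2(N,M)\le t\dim M$ by the five-term sequence. By Lemmas 2.1 and 2.2, $\pi_1^t(X)$ has a presentation with $s+1$ generators and $s+t$ relations. ∎

## 6. Proof of Theorem D

We may assume that $X$ is reduced. After replacing $k$ by its algebraic closure in $\mathcal O(X)$, we may also assume that $X$ is geometrically connected. Put $N=\pi_1^t(X_{\bar k})$ and $c=c(X)$.

Let $C_1,\dots,C_s$ be the components of the normalization of $X_{\bar k}$. By van Kampen [SGA1, IX 5.4], $\pi_1(X_{\bar k})$ is the free profinite product of the groups $\pi_1(C_i)$ and a free group $F$ of finite rank.

A test point of $X_{\bar k}$ either factors through a closed point, and then contributes no nontrivial element, or lifts to some $C_i$. Hence
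$$N\cong\pi_1^t(C_1)*\dots*\pi_1^t(C_s)*F.$$
The second cohomology of a free profinite product is the direct sum of the second cohomology groups of its factors [NSW, §4.1].

Let $X_1,\dots,X_c$ be the components of the normalization of $X$ that are projective of positive genus. Let $M$ be a finite $\mathbb F_\ell[[\pi_1^t(X)]]$-module. By (C2) and (C3), pullback gives an isomorphism
$$H^2(N,M)\cong\bigoplus_{i=1}^cH^2(X_{i,\bar k},M).$$
It commutes with the Frobenius $\phi$, because the maps $X_i\to X$ are defined over $k$.

Frobenius permutes the connected components of $X_{i,\bar k}$ transitively. So the $\phi$-invariants of the $i$-th summand inject into the cohomology of one component. By (C3),
$$\dim H^2(N,M)^\phi\le c\dim M.$$

Now take $M=\mu_\ell$ with $\ell\ne p$. The trace map identifies the $i$-th summand with the permutation module on the components of $X_{i,\bar k}$. Its invariants have dimension 1, so equality holds.

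Lemma 2.2 therefore gives $\varepsilon(\pi_1^t(X))=c$, and Lemma 2.1 gives $\operatorname{def}\pi_1^t(X)=1-c$. ∎
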